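# Cohen–Macaulay unions of components of the almost-commuting variety, and the Γ-commuting scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each finite subgroup $\Gamma\subset SL_2(\mathbb C)$, Gan and Ginzburg proved that the almost-commuting scheme is a reduced complete intersection with $n+1$ components. We determine exactly which unions of components are Cohen–Macaulay. We prove that the $\Gamma$-equivariant commuting scheme is reduced, irreducible and Cohen–Macaulay for every $\Gamma$, and that it is normal exactly when $\Gamma$ is cyclic. We also prove that every quiver scheme is reduced, and we disprove a conjecture of Gan and Ginzburg.

## 1. Results

Let $\Gamma\subset SL_2(\mathbb C)$ be finite. Let $Q$ be its McKay quiver, with vertex set $I$, extending vertex $o$ and minimal imaginary root $\delta$. For $\Gamma=1$ this is the one-loop quiver. Fix $n\ge1$ and put
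$$R_0=\operatorname{Rep}(Q,n\delta),\qquad R=R_0\oplus V,\qquad G=\prod_{a\in I}GL_{n\delta_a},$$
where $V=\mathbb C^n$ is the space at $o$. Write $g=\dim G=\dim R_0=n^2|\Gamma|$ and $\Gamma_n=S_n\ltimes\Gamma^n$.

Let $\mu_0$ be the moment map on $T^*R_0$, and let $\mu(x,i,j)=\mu_0(x)+ij$ be the moment map on $T^*R$. We study the schemes
$$M=M(\Gamma,n)=\mu^{-1}(0),\qquad C_\zeta=\mu_0^{-1}(\zeta)\quad(\zeta\in\mathbb C^I,\ \zeta\cdot\delta=0).$$
The scheme $C=C(\Gamma,n)=C_0$ parametrizes $\Gamma$-equivariant $\mathbb C[x,y]$-module structures on $\mathbb C[\Gamma]^n$. For $\Gamma=1$ we have $M=\{[X,Y]+ij=0\}$ and $C=\{[X,Y]=0\}$.

### Previous results

* Gan and Ginzburg [GG, Theorems 1.1.2 and 1.4.1] proved that $M$ is a reduced complete intersection of dimension $g+2n$, with irreducible components $M_0,\dots,M_n$. We fix the numbering in §3.2. For $\Gamma=1$, the vector $i$ generates a subspace of dimension $n-l$ at a general point of $M_l$.
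* For $\Gamma=1$, Ginzburg [Gi] proved that the normalization of $C_{\rm red}$ is Cohen–Macaulay. Sempliner and Yang [SY] recently proved that the commuting scheme of any complex reductive Lie algebra is normal and Cohen–Macaulay. For $\Gamma=1$ it follows that $M_0$ and $M_n$ are Cohen–Macaulay, and by linkage so are the unions complementary to them.
* For $\Gamma\ne1$ and $n=1$, the scheme $C$ is an integral complete intersection [CB1]. For general $n$, Craw and Yamagishi [CY, §3] show that $C/\!\!/G$ is reduced and leave the reducedness of $C$ open.
* Quiver schemes are known to be reduced when the moment map is flat along the semistable fibre [Z], and in finite ADE type at stability zero [BG]. Zhou [Z] raises the general question.

### New results

For $\emptyset\ne T\subset\{0,\dots,n\}$, let $M_T=\bigcup_{l\in T}M_l$, with its reduced structure.

**Theorem A.** *For every $\Gamma$ and $n$, the scheme $M_T$ is Cohen–Macaulay if and only if $T=\{0,\dots,l\}$ or $T=\{l,\dots,n\}$ for some $l$. For $0\le l<n$, the scheme $M_{\{0,\dots,l\}}\cap M_{\{l+1,\dots,n\}}$ is Gorenstein of codimension one in $M$.*

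**Theorem B.** *For every $\Gamma$, $n$ and $\zeta$, the scheme $C_\zeta$ is reduced, irreducible and Cohen–Macaulay of dimension $g+n$. In particular, the entries of $j$ generate the prime ideal of $M_0$ in $\mathbb C[M]$. The scheme $C$ is normal if and only if $\Gamma$ is cyclic.*

For $\Gamma=1$, Theorem B is the case $\mathfrak{gl}_n(\mathbb C)$ of [SY]. Our proof does not use [SY].

**Theorem C.** *Let $\mu_\alpha$ be the moment map of an arbitrary quiver in dimension $\alpha$.*

1. *If $(\alpha,\epsilon_a)\le0$ at every vertex $a$ with $\alpha_a\ge2$, then every nonempty central fibre $\mu_\alpha^{-1}(\zeta)$ is reduced and Cohen–Macaulay.*
2. *With no hypothesis on $\alpha$, every quiver scheme $\mu_\alpha^{-1}(\zeta)^{\theta\text{-ss}}/\!\!/GL(\alpha)$ is reduced.*
3. *For the highest root of $D_4$, the scheme $\mu_\alpha^{-1}(0)$ is a non-reduced complete intersection. Thus the reducedness conjecture of [GG, §3.2] is false.*

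### Method

We quantize $M$ to a $D$-module $\mathcal Q$ and reduce modulo a large prime. Two idempotents then define an exact functor that sends $\mathcal Q$ to the completed structure sheaf of $M$. Applying it to quotients of $\mathcal Q$ gives Theorems A and B.

The use of split Azumaya algebras follows Bezrukavnikov–Kaledin [BK] and Bezrukavnikov–Finkelberg–Ginzburg [BFG]. Lemma 3 adapts an argument of Levasseur and Stafford [LS]. The main new step is Proposition 6.

We abbreviate "maximal Cohen–Macaulay" to MCM.

## 2. A codimension estimate

### 2.1. Strata

For a quiver, let $q$ be the Tits form, let $(\ ,\ )$ be the symmetric form with $(\beta,\beta)=2q(\beta)$, and put $\mathsf p=1-q$. A semisimple point $x=\bigoplus x_t^{m_t}$ of $\mu_\alpha^{-1}(\zeta)$, with the $x_t$ distinct simples of dimension $\beta_t$, has *type* $(m_t,\beta_t)_t$. We use three known facts.

**(S1)** [CB1, Theorems 1.2, 1.3] The dimension vectors of simple points form the set $\Sigma_\zeta$. It consists of the positive roots $\beta\perp\zeta$ such that $\mathsf p(\beta)>\sum\mathsf p(\gamma_t)$ for every proper decomposition of $\beta$ into positive roots $\gamma_t\perp\zeta$. For $\beta\in\Sigma_\zeta$, the scheme $\mu_\beta^{-1}(\zeta)$ is an integral complete intersection of codimension $\beta\cdot\beta-1$. Its general point is simple, and its quotient has dimension $2\mathsf p(\beta)$.

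**(S2)** [CB3, §4], [BS, §3] Near a semisimple point $x$, equivariantly and étale locally over the quotient, $\mu_\alpha^{-1}(\zeta)$ is induced from the stabilizer of $x$ acting on a *slice*. The slice is the zero fibre of the moment map of the quiver with dimension vector $(m_t)$, with $\mathsf p(\beta_t)$ loops at $t$ and $-(\beta_s,\beta_t)\ge0$ edges between distinct vertices $s,t$. The analogous description holds at polystable points for any stability parameter. These statements are scheme-theoretic; see [Z, §2].

**(S3)** [CB3, §6] The fibre of the quotient map through $x$ has dimension at most $\alpha\cdot\alpha-1+\mathsf p(\alpha)-\sum_t\mathsf p(\beta_t)$.

Apply these facts to $Q$ with an extra vertex $\infty$ joined to $o$, and to $\alpha=\epsilon_\infty+n\delta$. A type has one summand $\beta_0$ involving $\infty$. Each other $\beta_t$ is $\delta$ or a real root of $Q$. Let $\rho=\sum m_t\beta_t$, summed over these real roots. Since $\mathsf p(\epsilon_\infty+v)=v_o-q(v)$, we have
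$$d:=n-\sum_{t\ge0}\mathsf p(\beta_t)=\rho_o+q(\rho)+\sum_{\beta_t=\delta}(m_t-1).\tag{1}$$
For any $\zeta\in\mathbb C^I$, the stratum of this type in $\mu^{-1}(\zeta)/\!\!/G$, if nonempty, has dimension $2n-2d$. The fibres over it have dimension at most $g+d$. Hence
$$\text{the preimage of the stratum has dimension at most }g+2n-d.\tag{2}$$

Direct sum gives an isomorphism
$$\mathbb C^{2n}/\Gamma_n=\operatorname{Sym}^n(\mathbb C^2/\Gamma)\cong M/\!\!/G;\tag{3}$$
see [CB2] and [CY, Proposition 3.1]. The bounds above show that every $M_l$ dominates $M/\!\!/G$.

### 2.2. Points with a nilpotent endomorphism

Let $\widetilde M=\mu^{-1}(\mathbb C^I)$ be the zero fibre of the moment map for $\mathfrak g'=[\mathfrak g,\mathfrak g]$. It is a complete intersection of dimension $g+2n+|I|$.

Let $N\subset\widetilde M$ be the set of points annihilated by a nonzero nilpotent element of $\mathfrak g$. It is a $G$-stable cone. It is closed because the projectivized nilpotent cone is proper.

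For $n\ge2$, let $Y\subset M$ be the closure of the set of points $(x,0,0)$ with
$$x\cong x_1^{\oplus2}\oplus x_2\oplus\dots\oplus x_{n-1},$$
where each $x_t$ is simple of dimension $\delta$. By (S1), $Y$ is an irreducible cone.

**Lemma 1.** *Every component of $N$ of codimension at most $3$ in $\widetilde M$ contains $Y$. For $n=1$ there are no such components.*

*Proof.* The semisimplification of a point of $N$ lies in $N$, so its type has some $m_t\ge2$. Fix such a type, and let $c$ be the rank of $\{\beta_t:t\ge1\}$. These vectors are orthogonal to $\zeta$. By (2), the points of $\widetilde M$ over this type have codimension at least $c+d$.

*Case 1: some real $\beta_t$, $t\ge1$, has $m_t\ge2$.* Consider the part of the slice quiver spanned by the real roots of $Q$ that occur. Let $\Delta$ be its connected component containing $t$. Its form is positive semidefinite, so $\Delta$ is Dynkin or extended Dynkin. In the second case, its imaginary root $\delta_\Delta$ maps to a positive multiple of $\delta$. In both cases the roots indexed by $\Delta$ are linearly independent, so $c\ge|\Delta|$. Also $d\ge\rho'_o+q(\rho')$, where $\rho'=\sum_{s\in\Delta}m_s\beta_s$.

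If $|\Delta|\ge4$, then $c\ge4$. If $|\Delta|=1$, then $q(\rho')\ge4$. Otherwise $c\ge2$ and $\Delta$ is $A_2$, $A_3$, $\widetilde A_1$ or $\widetilde A_2$. We claim that then $d\ge2$. This is clear if $q(\rho')\ge2$. If $q(\rho')\le1$, then $(m_s)$ is a root of $\Delta$ with a coefficient at least $2$, so $\Delta$ is extended. Moreover $(m_s)\ge\delta_\Delta$ if $q(\rho')=1$, and $(m_s)\ge2\delta_\Delta$ if $q(\rho')=0$. This proves the claim, so $c+d\ge4$.

*Case 2: some $\beta_t=\delta$ has $m_t\ge2$, and $\rho\ne0$.* Here $c\ge2$. Also $\rho_o+q(\rho)\ge1$, so $d\ge2$.

*Case 3: $\rho=0$.* Here $c=1$, so we may assume $d\le2$. Then every $m_t\le3$. Since $\zeta\cdot\delta=0$ and $\mathsf p(\epsilon_\infty+m\delta)=m\,\mathsf p(\delta)$, (S1) forces $\beta_0=\epsilon_\infty$. By (S2), a fibre of the quotient map is induced from the product of the nullcones of the schemes $M(1,m_t)$. By (S3), the nullcone of $M(1,m)$ has dimension at most $m^2+m-1$.

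For $m=2,3$, the points of this nullcone with nontrivial stabilizer form a set of dimension at most $m^2+m-2$, as follows.

* The part with $ij=0$ is the product of $V\cup V^*$ with the nilpotent commuting variety. The latter is irreducible of dimension $m^2-1$ [Ba]. On both components, the general point has a cyclic vector or covector, hence trivial stabilizer.
* The two matrices are simultaneously strictly triangularizable, so $ij\ne0$ forces $m=3$. The flag, the matrices and the factorization of their commutator then give at most $3+6+1=10$ parameters.

Thus $N$ meets each fibre in dimension at most $g+d-1$. The part of $N$ over this type therefore has codimension at least $d+2$, and only $d=1$ remains.

Let $\mathcal S\subset\widetilde M/\!\!/G$ be the stratum with $\rho=0$ and $d=1$. The simple points of dimension $\delta$ form a smooth family over $\delta^\perp$ with irreducible fibres. So $\mathcal S$ is irreducible, of dimension $|I|-1+2n-2$. The fibres of $N$ over $\mathcal S$ have dimension at most $g$. Hence a component of $N$ of codimension at most $3$ dominates $\mathcal S$. Being closed and $G$-stable, it contains every closed orbit over $\mathcal S$, and so contains $Y$. ∎

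## 3. The $D$-module in characteristic zero

### 3.1. The parameter

Let $D=D(R)$, and let $\tau:\mathfrak g\to D$ be the action by vector fields. Regard $\lambda\in\mathbb C^I$ as the character $\sum_a\lambda_a\operatorname{tr}_a$. Put
$$\mathcal Q=D/D(\tau-\lambda)(\mathfrak g),\qquad A=\mathcal Q^G.$$
Then $\mathcal Q$ is a $(D,A)$-bimodule. The entries of $\mu$ form a regular sequence, so $\operatorname{gr}\mathcal Q=\mathbb C[M]$ for the order filtration.

Let $\mathcal W$ be the Weyl algebra of the symplectic space $\mathbb C^{2n}$. **We fix $\lambda\in\mathbb Q^I$ such that**
$$\lambda\cdot\delta=0,\qquad A\cong\mathcal W^{\Gamma_n}.\tag{4}$$

Such a $\lambda$ exists by the Harish-Chandra isomorphism, which identifies these quantum Hamiltonian reductions with the spherical symplectic reflection algebras of $\Gamma_n$. See [GG] for $\Gamma=1$, [Ob, Go] for cyclic $\Gamma$, [EGGO] for the other groups, and [Lo, §6] for a uniform treatment.

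To match conventions, use the symmetrized quantum moment map $\tau^s$, which is independent of the orientation. The algebra $\mathcal W^{\Gamma_n}$ occurs at a rational parameter $\lambda^s$ with $\lambda^s\cdot\delta=\pm\frac12$ (take $k=c=0$ in [EGGO, §1.4]). Both signs occur: the formal adjoint negates $\tau^s$, and $\mathcal W^{\Gamma_n}$ is isomorphic to its opposite. On the identity element of $\mathfrak g$, the maps $\tau$ and $\tau^s$ differ by $\pm n/2$. So one of the two signs gives (4).

### 3.2. A chart

A superscript $\mathrm J$ denotes the case $\Gamma=1$. Thus $R^{\rm J}=\mathfrak{gl}_n\oplus V$ and $\lambda^{\rm J}=0$. Put $K=\prod_{a\ne o}GL_{n\delta_a}$. We use the standard reduction to the Kronecker quiver.

For $\Gamma\ne1$, orient $Q$ so that $o$ is a source. Let $P$ be the indecomposable representation of the Dynkin quiver $Q\setminus o$ of dimension $\delta-\epsilon_o$. The $K$-orbit of $P\otimes\mathbb C^n$ is open, with stabilizer a copy $\iota(GL_n)$ of $GL_n$. Since $\sum_{o\to a}\delta_a=2$, the arrows out of $o$ amount, over this point, to a pair of $n\times n$ matrices. Require the first to be invertible and normalize it to $1$. This gives a $G$-stable open set
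$$\Omega=K\times R^{\rm J}\subset R.$$
The group $K$ acts by left translation, and $h\in GL(V)$ acts by $(\kappa,r)\mapsto(\kappa\,\iota(h)^{-1},hr)$. For $\Gamma=1$ take $\Omega=R$.

Impose first the relations coming from $\operatorname{Lie}K$. Classically they cut out the zero section of $T^*K$. In the quantum case they give a rank one connection $\mathcal L$ on $K$. The remaining quantum relations become $\tau^{\rm J}(y)=(\lambda\cdot\delta)\operatorname{tr}y=0$ for $y\in\mathfrak{gl}(V)$. Hence
$$M\cap T^*\Omega=K\times M^{\rm J},\qquad\mathcal Q|_\Omega=\mathcal L\boxtimes\mathcal Q^{\rm J}.\tag{5}$$

Over the regular semisimple locus in $\mathfrak{gl}_n$ we can diagonalize étale locally. Let $i_r,j_r$ be the coordinates of $i,j$ in an eigenbasis, and put $\partial_r=\partial/\partial i_r$. Then $M$ is the product of a smooth variety with
$$\{i_1j_1=\dots=i_nj_n=0\}.\tag{6}$$
Likewise, $\mathcal Q$ is the external product of a rank one connection, the free $D$-module in the eigenvalues, and
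$$\boxtimes_{r=1}^n\ D(\mathbb A^1)/D(\mathbb A^1)\,i_r\partial_r.\tag{7}$$

The branches of (6) on which exactly $l$ of the $i_r$ vanish identically make up one irreducible component. This is $M_l$. These are all the components of $M$, since there are $n+1$ of them. Only $M_0$ lies in $\{j=0\}$.

### 3.3. Quotient bimodules

For a quotient $E$ of $\mathcal Q$, let $T(E)$ be the set of $l$ such that $M_l$ lies in the characteristic variety of $E$.

**Lemma 2.** *For each $l$ there is a quotient bimodule $E_l$ of $\mathcal Q$ with $T(E_l)=\{0,\dots,l\}$.*

*Proof.* The sections of $\mathcal Q$ whose support in $R$ has codimension greater than $l$ form a sub-bimodule. Let $E_l$ be the quotient. Its formation commutes with étale localization on $R$.

Each factor of (7) has the delta module at $i_r=0$ as a submodule, with quotient $\mathbb C[i_r]$. So (7) has a decreasing filtration whose $m$-th layer is the direct sum of the delta modules along the coordinate subspaces of codimension $m$. Every nonzero section of that layer has support of codimension exactly $m$. Thus, locally, $E_l$ consists of the layers $0,\dots,l$. ∎

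**Lemma 3.** *Let $E$ be a nonzero $(D,A)$-bimodule that is finitely generated over $D$. Then $E$ has Gelfand–Kirillov dimension at least $g+2n$ and projective dimension at most $g$ over $D$.*

*Proof.* The algebra $\mathcal W$ is finite over $A$ and contains $A$ as a bimodule summand. So $E'=E\otimes_A\mathcal W$ is finitely generated over $D$, with the same dimension as $E$.

Each generator of $\mathcal W$ shifts a good Bernstein filtration of the $D$-module $E'$ by a bounded amount. Hence $E'$ has the same dimension over $D$ as over the Weyl algebra $D\otimes\mathcal W^{\rm op}$. By Bernstein's inequality this is at least $(g+n)+n$.

The same argument applies to the $(A,D)$-bimodule $\operatorname{Ext}^m_D(E,D)$, whose dimension is at most $2(g+n)-m$. It therefore vanishes for $m>g$. Since $D$ has finite global dimension, $\operatorname{pd}_DE\le g$. ∎

We need one more quotient:
$$E_*=D\Big/\Big(D(\tau-\lambda)(\mathfrak g)+\sum_rD\partial_r\Big),$$
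where the $\partial_r$ now denote the constant vector fields along $V$. Every $u\in D^G$ has weight zero for scaling $V$, so $\partial_ru\in\sum_sD\partial_s$. Thus $E_*$ is a quotient bimodule.

By (5), $E_*|_\Omega$ surjects onto $\mathcal L\boxtimes\mathbb C[R^{\rm J}]$, so $E_*\ne0$. Its characteristic variety lies in $\{j=0\}$. By Lemma 3,
$$T(E_*)=\{0\}.\tag{8}$$

## 4. Reduction modulo $p$

### 4.1. Setup

The objects above, including projective resolutions of length at most $g$ of $\mathcal Q$, the $E_l$ and $E_*$, are defined over a finitely generated subring of $\mathbb C$. Localize this subring and specialize to $\Bbbk=\overline{\mathbb F}_p$ with $p$ large. By generic freeness, we may preserve the resolutions, isomorphisms, associated graded modules, irreducible components and dimensions used above, as well as the reducedness of $M$. In this section everything is over $\Bbbk$, with the same notation.

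Invariants also specialize correctly; compare [BFG]. Indeed, each $\Bbbk[T^*R]\otimes\Lambda^m\mathfrak g$ has a good filtration in Donkin's sense. By the Koszul resolution, so does $\Bbbk[M]$. Hence $\Bbbk[M]^G$ has the same Hilbert series as in characteristic zero. Lifting its generators to $D^G$ in characteristic zero, we see that (3) and (4) hold over $\Bbbk$, that $\operatorname{gr}A=\Bbbk[M]^G$, and that $D^G\to A$ is surjective.

The algebra $D$ is Azumaya of degree $p^{g+n}$ over its centre $S$. There is an equivariant ring isomorphism $F:\Bbbk[T^*R]\to S$ that raises scalars, coordinates and constant vector fields to the $p$-th power. The usual $p$-curvature formula is
$$\tau(y)^p-\tau(y^{[p]})=F(\mu_y)\qquad(y\in\mathfrak g).$$
We identify $\operatorname{Spec}S$ with $T^*R$ by $F$. Since $\lambda\in\mathbb F_p^I$, the module $\mathcal Q$ is a finite module over $\mathcal O=S/(F\mu)=\Bbbk[M]$. The ring $\mathcal O$ acts on $\operatorname{gr}\mathcal Q=\Bbbk[M]$ by Frobenius.

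Since $D$ is free over $S$, Lemma 3 gives
$$\mathcal Q,\ E_l\text{ and }E_*\text{ are MCM }\mathcal O\text{-modules}.\tag{9}$$

We use the following observation about a finite module with a good filtration over a reduced graded ring. *The module and its associated graded have the same rank at each minimal prime $\mathfrak p$.* Indeed, the Rees module has no $t$-torsion, so it is free over the discrete valuation ring at $(\mathfrak p,t)$.

Thus $\mathcal Q$ has rank $p^{g+2n}$ along each $M_l$. Each of our quotients $E$ has this rank along $M_l$ for $l\in T(E)$, and rank zero along the other components.

### 4.2. Two local statements

**Lemma 4.** *For $n\ge2$, the localization of $\mathcal Q$ at the generic point of $Y$ has a nonzero free summand.*

*Proof.* The condition is open. We first prove it for $\mathcal Q^{\rm J}$ at the origin.

Let $\Lambda\ne0$ be a left integral of the restricted enveloping algebra $u(\mathfrak{gl}_n)$, so that $\mathfrak{gl}_n\Lambda=0$. For a projective $u(\mathfrak{gl}_n)$-module $U$, the space of invariants is $\Lambda U$.

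Let $\Delta_m$ be the upper left $m\times m$ minor of the generic matrix $(x_{rs})$. The polynomial $h=\prod_{m<n}\Delta_m^{p-1}$ is a highest weight vector for $SL_n\times SL_n$, with the Steinberg weight in both factors. The corresponding Weyl module is simple, so $h$ generates $\mathrm{St}\boxtimes\mathrm{St}^*$.

For an antidiagonal term order, the leading monomial of $h$ is $\prod_{r+s\le n}x_{rs}^{p-1}$. Hence this simple module embeds in
$$L=\Bbbk[R^{\rm J}]/(x_{rs}^p,\,i_r^p).$$
Under conjugation it becomes $\mathrm{St}\otimes\mathrm{St}^*$. This module is projective over $u(\mathfrak{gl}_n)$ and has a nonzero invariant [J, II.3.18, II.10.2]. So $\tau(\Lambda)$ acts nontrivially on $L$.

The maximal ideal $\mathfrak m\subset S$ of the origin kills the $D$-module $L$, so $\tau(\Lambda)\notin\mathfrak mD$. There is a well-defined $\mathcal O$-linear map
$$\mathcal Q^{\rm J}\to D\otimes_S\mathcal O,\qquad u\mapsto u\,\tau(\Lambda).$$
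Its target is free, and the map is nonzero modulo $\mathfrak m$. Some coordinate therefore gives a surjection $\mathcal Q^{\rm J}_{\mathfrak m}\to\mathcal O_{\mathfrak m}$, which splits.

Translating the matrix variable, or its dual, by a scalar matrix is an automorphism of $D(R^{\rm J})$ fixing $\tau$. So the conclusion holds at all points $(a\cdot1,b\cdot1,0,0)$.

For general $\Gamma$, use (S1) to choose a simple point $x$ of dimension $\delta$ lying over the chart for $n=1$. Then $(x^{\oplus n},0,0)$ lies in $Y\cap T^*\Omega$ and has stabilizer $GL_n$. Under (5) it corresponds to a $GL_n$-fixed point of $M^{\rm J}$, which has the form just treated. Finally, $\mathcal L$ is locally free over the Frobenius twist of $K$. So $\mathcal Q$ has a free summand at this point of $Y$. ∎

Put $\widetilde{\mathcal O}=\Bbbk[\widetilde M]$ and $\widetilde{\mathcal Q}=D/D\tau(\mathfrak g')$.

**Lemma 5.** *The $\widetilde{\mathcal O}$-module $\widetilde{\mathcal Q}$ is MCM, and it is locally free outside $N$.*

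*Proof.* The symbols of a basis of $\tau(\mathfrak g')$ form a regular sequence. So the Chevalley–Eilenberg complex is an $S$-free resolution of length $\dim\mathfrak g'=\operatorname{codim}\widetilde M$. This proves the first claim.

Let $z\in\widetilde M\setminus N$ be a closed point, and let $0\ne y\in\mathfrak g'$ satisfy $y^{[p]}=0$. Then $\mu_y(z)=0$ and $d\mu_y(z)\ne0$. Hence $S_z[t]/(t^p-F\mu_y)$ is a regular local ring. It acts on $D_z$, with $t$ acting as right multiplication by $\tau(y)$. This module is MCM, hence free. So $U=D/\mathfrak m_zD$ is free over $\Bbbk[y]/(y^p)$.

This holds for every such $y$. By the Friedlander–Parshall criterion [FP], $U$ is a projective right $u(\mathfrak g')$-module. We may therefore lift $U$ to $D\otimes_S\widetilde{\mathcal O}_z$, compatibly with $u(\mathfrak g')$. By Nakayama's lemma and a comparison of ranks, $D\otimes_S\widetilde{\mathcal O}_z\cong\widetilde{\mathcal O}_z\otimes U$. Taking $\mathfrak g'$-coinvariants shows that $\widetilde{\mathcal Q}_z$ is free. ∎

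### 4.3. The idempotents

Let $Z=\mathcal O^G$. The map $z\mapsto z\cdot1$ embeds $Z$ in the centre of $A$, and $Z$ acts on $\operatorname{gr}A$ by Frobenius. So $A$ is finite of rank $p^{2n}$ over $Z$.

The centre $B$ of $\mathcal W$ is a polynomial ring in $2n$ variables. The centre of $A\cong\mathcal W^{\Gamma_n}$ is $B^{\Gamma_n}$, over which $A$ also has rank $p^{2n}$. Thus $Z\subset B^{\Gamma_n}$ is finite and birational. As $Z$ is normal by (3), we get $Z=B^{\Gamma_n}$.

Hats denote completion at the origin, and $\widehat A=A\otimes_Z\widehat Z$. Completions of positively graded domains are domains, and graded injections remain injective after completion.

Let $H\subset\Gamma_n$ be the stabilizer of a point of $\operatorname{Spec}B$ over the closed point of $\operatorname{Spec}\widehat Z$. An $H$-equivariant translation of $\mathcal W$ moves that point to $0$. So $\widehat A\cong\widehat{\mathcal W}^H$.

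Let $L_0$ be the simple $\mathcal W$-module at $0$, of dimension $p^n$. It is a projective representation of $\Gamma_n$, and it lifts to a linear one because $p\nmid|\Gamma_n|$. Diagonalizing $\gamma\ne1$ in a symplectic basis shows that its Brauer character on $L_0$ has absolute value at most $|\Gamma_n|p^{n-1}$. So, for large $p$, $L_0$ contains every irreducible representation of $\Gamma_n$. Lifting an invariant rank one idempotent of $\operatorname{End}L_0$ splits $\widehat{\mathcal W}$ equivariantly. Therefore
$$\widehat A\cong(\operatorname{End}L_0\otimes\widehat B)^H.\tag{10}$$

For each character $\chi:\Gamma_n\to\{\pm1\}$, let $f_\chi\in\widehat A$ be an equivariant projector onto a line of character $\chi$ in $L_0$. Let $e$ be a rank one idempotent of $\widehat D\cong\operatorname{Mat}_{p^{g+n}}(\widehat S)$.

**Proposition 6.** *For some $f=f_\chi$, we have $e\widehat{\mathcal Q}f\cong\widehat{\mathcal O}$.*

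*Proof. Step 1: each $e\widehat{\mathcal Q}f_\chi$ is MCM of rank one on every component.*

It is a summand of $\widehat{\mathcal Q}$, so it is MCM. Each $M_l$ dominates $\operatorname{Spec}Z$. Over $\operatorname{Frac}\widehat Z$, the element $f_\chi$ is a rank one idempotent in a matrix algebra of size $p^n$. So the rank along $M_l$ is $p^{g+2n}/(p^{g+n}p^n)=1$.

*Step 2: for $n\ge2$, some $e\widehat{\mathcal Q}f_\chi$ is free at the generic point $\eta$ of $\widehat Y$.*

Let $\mathfrak q\in\operatorname{Spec}Z$ be the image of the generic point of $Y$. Under (3) it has codimension two and inertia group of order two. This order is intrinsic: by purity, the inertia group is the fundamental group of the punctured spectrum of the strict henselization.

So the inertia group of $\mathfrak q$ for $\operatorname{Spec}B\to\operatorname{Spec}Z$ also has order two. Its generator is a symplectic reflection. Either that generator maps to a transposition in $S_n$, or $|\Gamma|=2$ and it generates one factor of $\Gamma^n$. In both cases some character $\chi:\Gamma_n\to\{\pm1\}$ is nontrivial on it.

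By (10), the simple $\widehat A$-modules at a geometric point are the multiplicity spaces in $L_0$ of the irreducible representations of the inertia group. At the image of $\eta$, none of them is killed by both $f_1$ and $f_\chi$. So these two idempotents generate the unit two-sided ideal there.

Hence $\widehat{\mathcal Q}_\eta$ is a quotient of a direct sum of copies of $(e\widehat{\mathcal Q}f_1)_\eta$ and $(e\widehat{\mathcal Q}f_\chi)_\eta$. By Lemma 4, one of these two modules surjects onto the local ring $\widehat{\mathcal O}_\eta$. By Step 1, the surjection is an isomorphism.

Let $f$ be the corresponding idempotent, and take $f=f_1$ if $n=1$. Put $\mathcal E=e\widehat{\mathcal Q}f$.

*Step 3: deforming $\mathcal E$ over $\widetilde M$.*

For $a\in I$, let $1_a\in\mathfrak g$ be the identity at the vertex $a$. Put $u_a=(\tau-\lambda)(1_a)$ and $z_a=u_a^p-u_a=F(\mu_{1_a})$. The $z_a$ form a regular sequence in $\widetilde{\mathcal O}$, with quotient $\mathcal O$. On $\widetilde{\mathcal Q}/(z_a)$, right multiplication by $\prod_a(1-u_a^{p-1})$ is an idempotent that commutes with $D^G$. Its image is $\mathcal Q$.

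Now complete. The right action of $D^G$ on $\widetilde{\mathcal Q}^\wedge$ generates a finite algebra over the complete local ring $\widetilde{\mathcal O}^\wedge$. Since $D^G\to A$ is surjective, the image of this algebra in $\operatorname{End}(\widetilde{\mathcal Q}^\wedge/(z_a))$ contains the projector onto $\widehat{\mathcal Q}f$. Lift that projector to an idempotent $\tilde f$.

Put $\widetilde{\mathcal E}=e\widetilde{\mathcal Q}^\wedge\tilde f$. By Lemma 5, this module is MCM and is locally free outside $\widehat N$. Also $\widetilde{\mathcal E}/(z_a)=\mathcal E$.

*Step 4: freeness.*

The $z_a$ form a regular sequence on $\widetilde{\mathcal E}$. So $\widetilde{\mathcal E}$ is free at each point of $\widehat M$ where $\mathcal E$ is free. In particular it is free at $\eta$ when $n\ge2$. By Lemma 1, its non-free locus has codimension at least $4$. The free locus is connected by Hartshorne's connectedness theorem, so $\widetilde{\mathcal E}$ has rank one there by Step 1.

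Suppose the non-free locus is nonempty, and localize at one of its generic points. We obtain a local complete intersection of dimension at least $4$, and an MCM module that is a line bundle on the punctured spectrum. By Grothendieck's parafactoriality theorem [SGA2, XI, 3.13], every line bundle on this punctured spectrum is trivial. The ring and the module have depth at least two, so the module is free. This is a contradiction.

Thus $\widetilde{\mathcal E}$ is free of rank one, and so is $\mathcal E$. ∎

For a bimodule $E$, put $\Phi(E)=e\widehat Ef$. This functor is exact.

**Corollary 7.** *Let $E$ be $E_*$ or one of the $E_l$. Then $\Phi(\mathcal Q)\to\Phi(E)$ is the quotient map $\widehat{\mathcal O}\to\widehat{\mathcal O}_{M_{T(E)}}$. The scheme $M_{T(E)}$ is Cohen–Macaulay, both over $\Bbbk$ and over $\mathbb C$.*

*Proof.* By (9) and Proposition 6, $\Phi(E)$ is an MCM quotient of the reduced ring $\widehat{\mathcal O}$. So it is the ring of a reduced union of components. By the ranks computed in §4.1, these components are indexed by $T(E)$.

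Thus $M_{T(E)}$ is Cohen–Macaulay at its vertex over $\Bbbk$. This property is open in a flat family, so it also holds at the vertex over $\mathbb C$. A cone that is Cohen–Macaulay at its vertex is Cohen–Macaulay. ∎

## 5. Proofs of Theorems A and B

### Proof of Theorem A

By Lemma 2 and Corollary 7, each $M_{\{0,\dots,l\}}$ is Cohen–Macaulay.

For a proper subset $T$ with complement $T^c$, the schemes $M_T$ and $M_{T^c}$ are geometrically linked in the reduced Gorenstein scheme $M$. By Peskine–Szpiro [PS, §1], one is Cohen–Macaulay if and only if the other is. In that case their intersection is Gorenstein of codimension one. This proves sufficiency and the last assertion.

Conversely, suppose that $M_T$ is Cohen–Macaulay. At the origin of (6), branches of $M_l$ and $M_{l'}$ meet in codimension at least $|l-l'|$. A Cohen–Macaulay local scheme is connected in codimension one, so $T$ is an interval. By linkage, $T^c$ is also an interval or is empty. Hence $T$ is an initial or a terminal interval. ∎

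### Proof of Theorem B

*The case $\zeta=0$.* The subscheme $\{j=0\}$ of $M$ is $C\times V$. So $M_0=C'\times V$ for an irreducible component $C'$ of $C_{\rm red}$. By Theorem A, $C'$ is Cohen–Macaulay of dimension $g+n$. We must prove that $C=C'$ as schemes. By generic freeness it suffices to do so over $\Bbbk$.

Let $\mathfrak a=(i_r^p,\partial_r^p)\subset S$, so that $\mathcal O/\mathfrak a=\Bbbk[C]$. Put $L_V=\Bbbk[V]/(i_r^p)$. Then
$$D/\mathfrak aD=D(R_0)\otimes\operatorname{End}L_V.$$
Let $\varepsilon\in\operatorname{End}L_V$ take the constant term. Write $\tau=\tau_0+\tau_V$ according to $R=R_0\oplus V$. Then $\partial_r\varepsilon=0$ and $\tau_V(y)\varepsilon=\varepsilon\tau_V(y)=0$.

So the class of $1\otimes\varepsilon$ in $\mathcal Q/\mathfrak a\mathcal Q$ satisfies the defining relations of $E_*$. It maps to the generator of $E_*/\mathfrak aE_*$. Hence the bimodule surjection
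$$\mathcal Q/\mathfrak a\mathcal Q\to E_*/\mathfrak aE_*$$
has a left $D$-linear section $s$.

After applying $\Phi$, the surjection has the section $w\mapsto s(w)f$. By (8) and Corollary 7, it becomes the map $\widehat{\mathcal O}_C\to\widehat{\mathcal O}_{C'}$. A local ring is indecomposable as a module over itself, so this split surjection is an isomorphism. Both schemes are cones, so $C=C'$.

*General $\zeta$.* We are again over $\mathbb C$. Direct sums of $n$ distinct simples of dimension $\delta$ show that $\dim C_\zeta\ge2n+(g-n)=g+n$. For the degree filtration, $\operatorname{gr}\mathbb C[C_\zeta]$ is a quotient of the domain $\mathbb C[C]$, which has dimension $g+n$. Hence
$$\operatorname{gr}\mathbb C[C_\zeta]=\mathbb C[C].\tag{11}$$
So $C_\zeta$ is integral and Cohen–Macaulay of dimension $g+n$, and it is normal if $C$ is.

*Normality.* By Serre's criterion, normality of $C$ can be tested in codimension one. Apply (2) to $C\times V\subset M$. It shows that only types with $d\le1$ matter. For such a type $\rho=m\delta$ and $d=m+\sum_{\beta_t=\delta}(m_t-1)$. At $\zeta=0$ the simples of real dimension vector are the vertex simples. So the slice is
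$$C(\Gamma,m)\times\prod_{\beta_t=\delta}C(1,m_t),$$
where the first factor is a point if $m=0$.

We have $C(1,1)=\mathbb A^2$. The scheme $C(1,2)$ is the product of $\mathbb A^2$ with the variety of $2\times3$ matrices of rank at most one, so it is normal. Thus $C(\Gamma,n)$ is normal if and only if $C(\Gamma,1)$ is.

If $\Gamma$ is cyclic of order $\ell$, then $C(\Gamma,1)=\{x_1y_1=\dots=x_\ell y_\ell\}$. It is singular only where two of the pairs $(x_r,y_r)$ vanish. That locus has codimension three, so $C(\Gamma,1)$ is normal.

For the other groups, consider the star with $r$ leaves of dimension $1$ and centre of dimension $2$. Its zero fibre consists of vectors $v_s\in\mathbb C^2$ and covectors $w_s$ with
$$w_sv_s=0\quad(1\le s\le r),\qquad\sum_sv_sw_s=0.$$
Let $X_r$ be the locus where, for some line $\ell\subset\mathbb C^2$, every $v_s$ lies in $\ell$ and every $w_s$ vanishes on $\ell$. For fixed $\ell$ only one equation remains, so
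$$\dim X_r=1+2r-1=2r.\tag{12}$$
Every point of $X_r$ has a nonscalar endomorphism, given by a nonzero map $\mathbb C^2/\ell\to\ell$ at the centre. So the differential of the moment map has rank less than $\alpha\cdot\alpha-1$ along $X_r$, where $\alpha$ is the dimension vector.

For $r=4$ the star is $\widetilde D_4$. By (S1), its zero fibre is a complete intersection of dimension $9$. It is singular along the divisor $X_4$, so it is not normal.

For any noncyclic $\Gamma$, choose a $D_4$ subdiagram of $Q\setminus o$, with highest root $\vartheta$. Choose $\zeta$ general among the vectors orthogonal to $\delta$ and to these four vertices. The root $\delta-\vartheta$ has no proper decomposition into positive roots orthogonal to $\zeta$, so it lies in $\Sigma_\zeta$. Take the direct sum of the corresponding simple and the vertex simples with multiplicities $\vartheta$. The slice there is the $\widetilde D_4$ fibre above. So $C_\zeta$ is not normal for $n=1$. By (11), neither is $C(\Gamma,1)$. ∎

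## 6. Proof of Theorem C

**(1)** We may assume that the quiver is connected and that every $\alpha_a>0$. If it is extended Dynkin and $\alpha=m\delta$, apply Theorem B.

In all other cases we prove, by induction on the number of vertices, that $\mu_\alpha^{-1}(0)$ is a reduced complete intersection of codimension $\alpha\cdot\alpha-1$. The result for other $\zeta$ then follows by passing to associated graded rings.

If $\alpha\in\Sigma_0$, use (S1). Otherwise the vertex set splits as $I'\sqcup I''$, with a single edge between the two parts, joining $a'\in I'$ to $a''\in I''$. Moreover $\alpha_{a'}=1$, and one of the following holds:

* $\alpha_{a''}=1$;
* $I''$ is extended Dynkin with extending vertex $a''$, and $\alpha|_{I''}=m\delta$.

For $\alpha$ in the fundamental region this is [CB1, Theorem 8.1]. If instead $(\alpha,\epsilon_a)>0$ for some $a$, then $\alpha_a=1$. In that case $a$ is a leaf attached to a vertex of dimension one, which gives the first alternative.

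Summing the traces of the equations on $I'$ shows that the joining edge contributes zero at $a'$. So the zero fibre is, respectively,
$$\mu_{\alpha|I'}^{-1}(0)\times\{xy=0\}\times\mu_{\alpha|I''}^{-1}(0)\qquad\text{or}\qquad\mu_{\alpha|I'}^{-1}(0)\times M(\Gamma,m).$$
The restricted dimension vectors appearing here satisfy the hypothesis. Each has an entry $1$, so none is $m'\delta$ with $m'\ge2$. Induction, (S1) and [GG] finish the proof.

**(2)** By (S2) we may assume $\theta=\zeta=0$. We induct on $\sum_a\alpha_a$, using a scheme-theoretic form of a reduction in [CB2]. If (1) applies, we are done.

Otherwise there is a loop-free vertex $a$ with $v=\alpha_a\ge2$ and $\dim W<2v$. Here $W$ is the direct sum of the neighbouring spaces, one for each edge at $a$. Collect the arrows at $a$ into maps $\phi:\mathbb C^v\to W$ and $\psi:W\to\mathbb C^v$. After absorbing signs, the equation at $a$ is $\psi\phi=0$. The other equations involve $\phi$ and $\psi$ only through $\phi\psi$.

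The scheme $\{\psi\phi=0\}$ is reduced [DS]. By the first fundamental theorem of invariant theory, its quotient by $GL_v$ is the reduced variety
$$\{X\in\operatorname{End}W:\ X^2=0,\ \operatorname{rk}X\le v\}.$$
Every square-zero $X$ has rank at most $\lfloor\dim W/2\rfloor\le v-1$. So this variety is unchanged when $v$ is replaced by $v-1$.

The remaining equations are $GL_v$-invariant, so imposing them commutes with taking the quotient. They are the same for $\alpha$ and for $\alpha-\epsilon_a$. Thus the two quiver schemes are isomorphic, and induction applies.

**(3)** The highest root of $D_4$ is the star of §5 with $r=3$. Every root of $D_4$ has $\mathsf p=0$. So $\alpha$ lies in the set $\Sigma_0'$ of [GG], which is defined by the weak form of the inequalities in (S1). Gan and Ginzburg conjectured that $\mu_\alpha^{-1}(\zeta)$ is reduced for all $\alpha\in\Sigma'_\zeta$.

By [CB1, Theorem 1.1], $\mu_\alpha^{-1}(0)$ is a complete intersection of dimension $12-6=6$. By (12), it is singular along the six-dimensional set $X_3$. It is therefore not generically reduced. ∎
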